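\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\o{\Omega}
\def\E{\mathcal E}
\def\H{\mathcal H}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\qed}{\hfill$\square$\par\medbreak}

\title{Boundary continuity for the Neumann Laplacian\\ in nearly Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We determine how far the Lipschitz condition on a domain in $\R^n$, $n\ge4$, can be relaxed without losing the continuity up to the boundary of Neumann eigenfunctions and of solutions to the Neumann problem. The threshold is the modulus of continuity $r(\log\log\frac1r)^{2(n-2)/(n-3)}$. We also show that the best exponent in the boundary H\"older estimate for domains with Lipschitz constant $L$ is $\exp(-L^{(n-3)/(2n-4)+o(1)})$.
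\end{abstract}

\section{Introduction}\label{intro}

The subject of this paper is the boundary behavior of functions $u\in W^{1,2}(\o)$ such that
\begin{equation}\label{weak}
\int_\o\nabla u\cdot\nabla\phi=\int_\o F\phi\qquad\hbox{for every $\phi\in W^{1,2}(\o)$.}
\end{equation}
Here $\o$ is a bounded domain in $\R^n$ which is locally the region above the graph of a continuous function. Equation \eqref{weak} is the weak form of $-\Delta u=F$ with homogeneous Neumann conditions. The choice $F=\lambda u$ gives the eigenfunctions of the Neumann Laplacian.

Boundedness of solutions requires little of $\o$. It follows from an integral condition on the isocapacitary function, both for bounded data \cite{Ma} and for eigenfunctions \cite{CM}, and every H\"older domain satisfies that condition. Continuity on $\overline\o$ is classical when $\o$ is Lipschitz. One flattens the boundary, reflects, and applies the theorem of De Giorgi and Nash \cite{DG,Na}; see \cite{Ni} for a general account. Bass and Hsu \cite{BH} proved heat kernel bounds in H\"older domains, and identified the Kuramochi boundary with the Euclidean one in Lipschitz domains. Lipschitz domains with H\"older cusps are treated in \cite{FT}. A non-Lipschitz domain in which the Neumann Laplacian does not generate a semigroup on $C(\overline\o)$ is given in \cite{Bi}.

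For a graph with Lipschitz constant $L$, rescaling and flattening produce an operator whose ellipticity ratio is of order $L^2$. The Harnack inequality of Bombieri and Giusti \cite{BG} then gives the H\"older exponent $e^{-CL}$. Since this is positive, one expects that the Lipschitz constant may be allowed to blow up slowly at small scales. The question is:
$$\hbox{which moduli of continuity of $\partial\o$ force solutions to be continuous on $\overline\o$?}$$
To the best of our knowledge, neither the critical modulus nor the true dependence of the H\"older exponent on $L$ has been identified in any dimension $n\ge4$.

We find both. They are governed by the number
\begin{equation}\label{an}
a_n=\frac{2(n-2)}{n-3}=2+\frac2{n-3}.
\end{equation}
The modulus $r(\log\log\frac1r)^a$ ensures continuity if $a<a_n$, and does not if $a>a_n$. The H\"older exponent is $\exp(-L^{1/a_n+o(1)})$. Thus it is much larger than $e^{-CL}$, but smaller than any negative power of $L$. The endpoint $a=a_n$ and the dimensions $n\le3$ are not treated here.

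The following heuristic accounts for \eqref{an}. A positive solution can drop by a factor $e^{-N}$ along a channel of width $w$ only if the channel has length $Nw$. Setting up such a drop takes a vertical distance $N$ times that length. The drop also requires outlets whose total conductance is $N^2$ times that of the channel, so the configuration at the next scale must be larger by a factor $N^{2/(n-3)}$. The channel has to persist until the next one is set up, while a wall of thickness $w$ has height at most $Lw$. Hence $L\gtrsim N^{a_n}$.

The positive results rest on Moser's logarithmic estimate \cite{Mo}, restricted to a band of levels. The main point is that the cutoff functions at each scale are built from truncations of the solution itself on horizontal sections at the two preceding scales. The counterexamples are systems of pipes and perforated plates, which we analyze by Agmon's method of exponential weights \cite{Ag}.

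Section \ref{main} contains the statements, and Section \ref{prel} the basic tools. The model domains are constructed in Section \ref{model}. The results on Lipschitz domains are proved in Section \ref{lip}, and those on continuity in Section \ref{cont}. Section \ref{appl} gives an application to the heat semigroup.

\section{Main results}\label{main}

Throughout, $n\ge4$. Points of $\R^n$ are written $(x,y)$ with $x\in\R^{n-1}$, and $B_r$ is the ball of radius $r$ centered at $0$. A \emph{modulus} is a function $\omega:[0,\infty)\to[0,\infty)$ with $\omega(0)=0$ such that
\begin{equation}\label{mod}
\omega(r)\ge r,\qquad \omega(r)/r\ \hbox{is non-increasing},\qquad \omega(r)/\sqrt r\ \hbox{is non-decreasing}.
\end{equation}
An \emph{$\omega$-epigraph} is a set $\{y>f(x)\}$, where $f(0)=0$ and $|f(x)-f(x')|\le\omega(|x-x'|)$ on $\R^{n-1}$.

\subsection{Continuity up to the boundary}

For $a>0$, let
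$$\omega_a(r)=Ar\big(\log\log(A+1/r)\big)^a,$$
where $A$ is so large that \eqref{mod} holds. A bounded domain is \emph{of class $\omega_a$} if, for some $A$, it agrees near each boundary point with an $\omega_a$-epigraph in orthogonal coordinates centered at that point.

\begin{theorem}\label{T1}{\bf [Continuity of solutions and eigenfunctions]}
Let $\o$ be a bounded domain of class $\omega_a$, with
\begin{equation}\label{cond}
a<a_n.
\end{equation}
Then every solution to \eqref{weak} with $F\in L^\infty(\o)$, and every Neumann eigenfunction, belongs to $C(\overline\o)$.
\end{theorem}

The number $a_n$ in \eqref{cond} cannot be increased.

\begin{theorem}\label{T2}{\bf [Sharpness of condition \eqref{cond}]}
For every $a>a_n$ there exists a bounded domain $\o$ of class $\omega_a$ in which some solution to \eqref{weak} with $F\in L^\infty(\o)$, and some Neumann eigenfunction, do not belong to $C(\overline\o)$.
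\end{theorem}

\subsection{The H\"older exponent in Lipschitz domains}

Let $\o$ be an epigraph. We call $u$ \emph{Neumann harmonic in $B_R$} if $u\in W^{1,2}\cap L^\infty(\o\cap B_R)$ and $\int_\o\nabla u\cdot\nabla\phi=0$ for every $\phi\in W^{1,2}(\o)$ vanishing outside a compact subset of $B_R$.

\begin{theorem}\label{T3}{\bf [H\"older estimate]}
Let $\kappa>1/a_n$, and let $L$ be sufficiently large, depending on $n$ and $\kappa$. If $\o$ is an $\omega$-epigraph with $\omega(r)=Lr$, and $u$ is Neumann harmonic in $B_1$, then
\begin{equation}\label{holder}
\osc_{\o\cap B_r}u\le 2r^\alpha\osc_{\o\cap B_1}u\qquad\hbox{for $0<r\le1$, with $\alpha=\exp(-L^\kappa)$.}
\end{equation}
\end{theorem}

\begin{theorem}\label{T4}{\bf [Sharpness of the exponent in \eqref{holder}]}
Let $0<\kappa<1/a_n$, and let $L$ be sufficiently large, depending on $n$ and $\kappa$. Then there exist an $\omega$-epigraph $\o$ with $\omega(r)=Lr$, and a Neumann harmonic function $u$ in $B_1$, such that $|u|\le1$ and
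$$\osc_{\o\cap B_r}u\ge1\qquad\hbox{for $r=\exp(-\exp(L^\kappa))$.}$$
\end{theorem}

Together, these theorems say that the best $\alpha$ for which \eqref{holder} holds in all $L$-Lipschitz epigraphs is $\exp(-L^{1/a_n+o(1)})$ as $L\to\infty$.

\section{Background and preliminaries}\label{prel}

In this section $\o$ is an $\omega$-epigraph, unless otherwise stated. Its sections $\o_y=\{x:f(x)<y\}$ increase with $y$. Integrals and level sets are taken within $\o$. The constants $c,C>0$ depend only on $n$, and $\approx$ denotes comparability up to such constants. We set $\chi(t)=\min\{1,t_+\}$.

We begin with an inequality of isocapacitary type.

\begin{lemma}\label{iso}
If $\phi\in W^{1,2}(\o)$ and $E\subset\o$ has finite measure, then
$$\|\phi\|_{L^2(E)}\le C\,\omega(|E|^{1/n})\,\|\nabla\phi\|_{2}.$$
\end{lemma}

\noindent{\bf Proof.} For $z\in\o$, the ball of radius $r$ centered at $z+3\omega(r)e_n$ lies in $\o$. Let $\phi_r(z)$ be the mean of $\phi$ over this ball. Integrating first along the vertical segment and then along radii gives $\|\phi-\phi_r\|_2\le4\omega(r)\|\nabla\phi\|_2$. Next, lift the ball by $3\omega(2r)-3\omega(r)\le3\omega(r)$, and use the Poincar\'e inequality on its double. This gives
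$$\|\phi_r-\phi_{2r}\|_\infty\le C\omega(r)r^{-n/2}\|\nabla\phi\|_2.$$
Since $\omega(2^jr)\le2^j\omega(r)$, $n>2$ and $\phi_r\to0$ as $r\to\infty$, the same bound holds for $\|\phi_r\|_\infty$. Choose $r=|E|^{1/n}$.\qed

The next two lemmas follow by the truncation methods of Maz'ya \cite{Ma} and De Giorgi \cite{DG}. We include the proofs because the constants matter.

\begin{lemma}\label{sup}
Let $\H$ be the space of functions in $W^{1,2}(\o)$ that vanish outside a given bounded set. Suppose that $u\in\H$ satisfies the identity in \eqref{weak} for every $\phi\in\H$, and that $|F|\le1_E$. Then $\|u\|_\infty\le C\omega(|E|^{1/n})^2$.
\end{lemma}

\noindent{\bf Proof.} Let $\phi_t=(|u|-t)_+$, $I(t)=\int_E\phi_t$ and $\mu(t)=|E\cap\{|u|>t\}|$, so that $I'=-\mu$ a.e. The equation gives $\|\nabla\phi_t\|_2^2\le I(t)$. By Lemma \ref{iso} and \eqref{mod},
$$I\le C\mu\,\omega(\mu^{1/n})^2\le C\omega(|E|^{1/n})^2|E|^{-1/n}\mu^{1+1/n}.$$
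Integrating this differential inequality shows that $I(t)=0$ for some $t\le C\omega(|E|^{1/n})^2$. For that $t$ we have $\phi_t=0$.\qed

\begin{lemma}\label{small}
Let $\omega(r)=L\max\{r,\sqrt r\}$, and let $h\ge0$ be Neumann harmonic in $B_1$. If $|\{h<1\}\cap B_1|\le cL^{-2n}$, then $h\ge\frac12$ in $\o\cap B_{1/2}$.
\end{lemma}

\noindent{\bf Proof.} Let $r_i=\frac12+2^{-i-1}$ and $m_i=|\{h<r_i\}\cap B_{r_i}|$. Let $\eta_i$ be a standard cutoff between $B_{r_{i+1}}$ and $B_{r_i}$. Caccioppoli's inequality gives $\|\nabla(\eta_i(r_i-h)_+)\|_2^2\le C4^im_i$. By Lemma \ref{iso}, $m_{i+1}\le C16^iL^2m_i^{1+1/n}$. Hence $m_i\to0$ if $m_0\le cL^{-2n}$.\qed

We shall also need Moser's logarithmic estimate in a form localized to a band of levels.

\begin{lemma}\label{log}
Let $h$ be Neumann harmonic in $B_R$, with $\inf h>0$, and let $v=\log h$. Then
\begin{equation}\label{moser}
\int_{B_{R/2}}|\nabla v|^2\le CR^{n-2}.
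\end{equation}
Moreover, let $0<b<b'$ and $y^*\in\R$. Let $\eta:\o\cap\{y\le y^*\}\to[0,1]$ be locally Lipschitz, with $\nabla\eta\in L^2$ and $\eta=0$ outside $B_{R/2}$. Assume that $|v|\ge b'$ wherever $y=y^*$ and $\eta>0$. Then
\begin{equation}\label{band}
\int_{\{y<y^*,\,|v|<b\}}\eta^2|\nabla v|^2\le16\int_{\{y<y^*,\,|v|<b'\}}|\nabla\eta|^2+Ce^{-(b'-b)/2}R^{n-2}.
\end{equation}
\end{lemma}

\noindent{\bf Proof.} Testing the equation with $\zeta/h$ gives $\int\nabla v\cdot\nabla\zeta=\int\zeta|\nabla v|^2$ for every bounded test function $\zeta$. The square of a standard cutoff yields \eqref{moser}.

Now let $\psi(t)=e^{-(|t|-b)_+/2}$ and $\varphi=(\psi-\psi(b'))_+$. The function $\eta^2\varphi(v)$ vanishes for $y=y^*$, so its extension by zero is an admissible $\zeta$. Thus
$$\int\eta^2(\varphi-\varphi')(v)|\nabla v|^2=2\int\eta\,\varphi(v)\nabla v\cdot\nabla\eta,$$
with both integrals taken over $\{y<y^*,\,|v|<b'\}$. On $(-b',b')$ we have $\varphi-\varphi'\ge\frac12\psi-\psi(b')$ and $\varphi\le\psi\le1$. Young's inequality and \eqref{moser} give \eqref{band}.\qed

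Finally, let $\o$ be a bounded domain of class $\omega_a$. Lemma \ref{iso} and a partition of unity give $\|\phi\|_{L^2(E)}\le C_\o|E|^{1/(2n)}\|\phi\|_{W^{1,2}}$. Hence $W^{1,2}(\o)$ embeds into $L^q(\o)$ for some $q>2$, and compactly into $L^2(\o)$. This has two known consequences.

First, let $\nu(s)$ be the infimum of $\|\nabla\phi\|_2^2$ among functions with $|\{\phi\ge1\}|\ge s$ and $|\{\phi>0\}|\le|\o|/2$. If $\int_0ds/\nu(s)<\infty$, then solutions to \eqref{weak} with bounded $F$ are bounded \cite{Ma}, and so are eigenfunctions \cite[Theorem 2.3]{CM}. This applies here, since $\nu(s)\ge c_\o s^{1-1/n}$.

Second, the embedding into $L^q$ implies that the Neumann heat semigroup satisfies
\begin{equation}\label{ultra}
e^{t\Delta}:L^2(\o)\to L^\infty(\o)\quad\hbox{boundedly, for every $t>0$;}
\end{equation}
see \cite[Section 2.4]{Da}.

\section{A class of model domains}\label{model}

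Put $d=n-2$ and write $x=(s,\xi)\in\R\times\R^d$. Let $w_0>0$, and let $N_0,N_1,\dots$ be integers with $N_k\le N_{k+1}\le N_k+1$, where $N_0$ is sufficiently large depending on $n$. Define
\begin{gather*}
w_k=N_k^{-2/(n-3)}w_{k-1}\quad(k\ge1),\qquad M_k=\lceil\log^2N_k\rceil,\qquad b_k=\frac{w_k}{M_k},\qquad \rho_k=\frac{b_k}{\lceil(N_{k+1}+1)^{1/d}\rceil},\\
D_k=2N_kw_k,\qquad s_{k,j}=D_k+jw_k,\qquad Y_k=\sum_{l\ge k}(N_{l+1}+M_l)D_l\approx N_k^2w_k .
\end{gather*}
Let $\omega$ be a modulus such that
\begin{equation}\label{hyp}
N_k^{a_n}\log^3N_k\le\omega(w_k)/w_k\le N_k^5\qquad\hbox{for every $k$.}
\end{equation}
Since $Y_k/b_{k+1}\approx N_k^{a_n}M_k$, we have
\begin{equation}\label{thick}
\omega^{-1}(Y_k)\le b_{k+1}/20\le\rho_k/20 .
\end{equation}

\subsection{Pipes and plates}

Divide the cube $Q_k=[b_k,2b_k]^d$ into cubic \emph{cells} of side $\rho_k$, numbered from $0$. The \emph{core} of a cell is the concentric closed cube of side $\rho_k/4$. Its \emph{hole} is the concentric open cube of side $3\rho_k/4$. Let $J_{k,j}=\{|s-s_{k,j}|\le w_k/8\}$. We introduce three kinds of \emph{pieces} in $\R^{n-1}$, and call $k$ their generation.

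\begin{itemize}
\item For $k\ge0$ and $0\le i\le N_{k+1}$, the \emph{pipe} $(k,i)$ is the product of the interval $[s_{k+1,i}-w_{k+1}/8,\ s_{k,i+M_k}+w_k/8]$ and the core of cell $i$ of $Q_k$.
\item For $k\ge1$ and $0\le j\le N_k$, the \emph{plate} $(k,j)$ is the product of $J_{k,j}$ and a perforated cube. The latter is $[0,3b_{k-1}]^d$ minus the holes of all cells of $Q_{k-1}$ and $Q_k$, except that cell $j$ of $Q_{k-1}$ and, if $j\ge M_k$, cell $j-M_k$ of $Q_k$ are left intact.
\item For the same $k$ and $j$, the \emph{plug} $(k,j)$ is $J_{k,j}\times Q_k$.
\end{itemize}

Thus the pipe $(k,i)$ joins the plate $(k+1,i)$ to the plate $(k,i+M_k)$, and passes through the intermediate plates without touching them. If $k=0$ or $i+M_k>N_k$, the second plate does not exist, and we call the pipe \emph{blind}.

Assign the height $y_E=0$ to every pipe or plate $E$, and the height $y_E=Y_k-jD_k$ to the plug $(k,j)$. Add the mirror images of all pieces under $s\mapsto-s$, with the same heights. Set
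$$f(x)=\inf_E\big\{y_E+\omega({\rm dist}_\infty(x,E))\big\},\qquad\o=\{y>f(x)\},\qquad\o^+=\o\cap\{s>0\},$$
where ${\rm dist}_\infty$ refers to the maximum norm. By \eqref{mod}, $\omega$ is increasing and subadditive. Since the pipes accumulate at $0$, it follows that $\o$ is an $\omega$-epigraph.

A piece $E$ is \emph{present} at height $y$ if $y>y_E$. The section $\o_y$ is the union of the $\omega^{-1}(y-y_E)$-neighborhoods of the pieces that are present. From now on, the names of the pieces refer to these neighborhoods.

Let $Y_{k+1}<y\le Y_k$. By \eqref{thick}, the following facts hold in $\{s>0\}$.
\begin{itemize}
\item The pipes of generations $\le k$ are pairwise disjoint, and so are the plates of generations $\le k+1$.
\item Each of these pipes meets only the plates that it joins, and the present plugs of its own generation that it reaches.
\item No plug of generation $<k$ is present, and all plugs of generation $k+1$ are present.
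\end{itemize}

Finally we introduce a potential at the ends of the blind pipes. Let $G_0=\o\cap\{s>D_0/2,\ y<Y_1\}$. For $k\ge1$, let $G_k$ be the set of points $(x,y)\in\o$ such that $x$ lies in a pipe of generation $k$, and
$$s>s_{k,N_k}+w_k/2,\qquad y<Y_k-N_kD_k.$$
Note that $Y_k-N_kD_k>Y_{k+1}$, that $|G_k|\ge N_k^{-C}w_k^n$, and that $G_k\subset B_r$ for $r=N_k^Cw_k$. Let $V=w_k^{-2}$ on $G_k$ and on its mirror image, and $V=0$ elsewhere. Then $V\in L^1(\o)$.

\subsection{A weight and a Hardy inequality}

Let $P_k=\sum_{l<k}M_l$. Let $\tau_k(s)$ be the continuous function which equals $j$ for $|s-s_{k,j}|\le w_k/4$, $0\le j\le N_k$, is affine between these intervals, and is constant on the two remaining half-lines. For $k\ge1$ and $Y_{k+1}\le y\le Y_k$, put $\sigma=(Y_k-y)/D_k$, and define on $\o^+$
$$
\Psi=\begin{cases}
P_l+j&\hbox{on the plate and plug $(l,j)$ and the pipe $(l-1,j)$, $l\le k$,}\\
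P_k+\min\{i+M_k,\max\{\tau_k(s),\sigma\}\}&\hbox{on the pipe $(k,i)$,}\\
\min\{P_{k+1}+\tau_{k+1}(s),P_k+\sigma\}&\hbox{on all other pieces.}
\end{cases}
$$
These formulas agree on overlaps. Indeed, where the pipe $(k,i)$ meets the plate $(k+1,i)$, the last two both give $P_k+\min\{i+M_k,\sigma\}$. Where it meets the plate $(k,i+M_k)$, we have $\tau_k=i+M_k$. Where it meets the plug $(k,j)$, we have $\sigma<j=\tau_k\le i+M_k$.

At $y=Y_{k+1}$, the definitions for $k$ and for $k+1$ both give $P_{k+1}+i$ on the pipe $(k,i)$, and $P_{k+1}+\tau_{k+1}$ on all pieces of generation $\ge k+1$. Hence $\Psi$ is locally Lipschitz in $\o^+\cap\{y<Y_1\}$. Observe that
\begin{equation}\label{psi}
\Psi\ge P_k+N_k\ \hbox{ on $G_k$},\qquad \Psi\le P_{k+1}\ \hbox{ on }\ W_k=\o^+\cap\{s\le D_{k+1},\ Y_{k+1}<y\le Y_k\}.
\end{equation}

\begin{lemma}\label{hardy}
Let $k\ge2$. For a.e.\ $y\in(Y_{k+1},Y_k)$ and every $g\in W^{1,2}(\o_y\cap\{s>0\})$,
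$$\int_{\o_y\cap\{s>D_{k+1}\}}|\nabla\Psi|^2g^2\,dx\le C_0\E,\qquad\hbox{where}\quad\E=\int_{\o_y\cap\{s>0\}}\big(|\nabla g|^2+Vg^2\big)\,dx.$$
Here $\nabla\Psi$ is the full gradient in $(x,y)$, and $C_0$ depends only on $n$.
\end{lemma}

\noindent{\bf Proof.} Write $\langle X\rangle$ for the mean of $g^2$ over $X$. The conductance $c_l=\rho_l^d/D_l$ of a pipe of generation $l$ satisfies
\begin{equation}\label{conduct}
c_{l-1}\approx N_l^2c_l\approx b_l^d/w_l .
\end{equation}
For $l\le k$, let $O_{l,i}$ be the segment of the pipe $(l,i)$ over $J_{l+1,i}$, and set $S_l=c_l\sum_i\langle O_{l,i}\rangle$.

\smallskip\noindent{\bf Step 1.} Let $X'$ and $X''$ be segments of a pipe of generation $l\le k$. Integration in $s$ gives
\begin{equation}\label{pipe}
c_l\langle X'\rangle\le2c_l\langle X''\rangle+C\int_{\rm pipe}|\nabla g|^2 .
\end{equation}

Next consider a plate $(l,j)$ with $l\le k+1$, together with its plug if that is present. Its part over $J_{l,j}$ is $J_{l,j}\times\Sigma$. Here $\Sigma$ is a cube of side $\approx b_{l-1}$ with cubic holes, each concentric with its cell and with side between $\frac12$ and $\frac34$ of that of the cell. A function on $\Sigma$ extends into the holes, cell by cell, with its Dirichlet integral multiplied by at most $C$ (as in \cite{CS}).

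Apply the Poincar\'e inequality to the extension along chains of $O(\log N_l)$ nested cubes, and average in $s$. For $\rho\ge\rho_l/4$ we obtain
\begin{equation}\label{plate}
\langle X'\rangle\le C\langle X''\rangle+CM_l\,\rho^{2-d}w_l^{-1}\int_{\rm plate}|\nabla g|^2,
\end{equation}
whenever each of $X'$, $X''$ is the product of $J_{l,j}$ with either $\Sigma$ or a cube in $\Sigma$ of side at least $\rho$.

If the plug is present, the plate contains $X_{l,j}=J_{l,j}\times[0,3b_l]^d$, and we claim that
\begin{equation}\label{plug}
w_l^{-2}\int_{X_{l,j}}g^2+D_{l-1}^{-2}\int_{\rm plate}g^2\le Cc_{l-1}\langle O_{l-1,j}\rangle+C\int_{\rm plate}|\nabla g|^2 .
\end{equation}
For the first term, use \eqref{plate} with $X''=O_{l-1,j}$ and $\rho=b_l/4$, together with \eqref{conduct} and $M_lb_l^2\le w_l^2$. For the second, integration in $s$ reduces the integral to $J_{l,j}\times\Sigma$. Then use \eqref{plate} with $\rho=\rho_{l-1}/4$, together with
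$$w_lb_{l-1}^d\le Cc_{l-1}D_{l-1}^2,\qquad M_lb_{l-1}^d\rho_{l-1}^{2-d}\le CD_{l-1}^2.$$

\smallskip\noindent{\bf Step 2.} We bound $S_l$ for $l\le k$. If the pipe $(l,i)$ is not blind, use \eqref{pipe} to pass to its last segment, and then \eqref{plate} with $\rho=\rho_l/4$ in the plate $(l,i+M_l)$. This gives
$$c_l\langle O_{l,i}\rangle\le Cc_l\langle O_{l-1,i+M_l}\rangle+C\int_{{\rm pipe}\,\cup\,{\rm plate}}|\nabla g|^2 .$$
If the pipe is blind and $l<k$, it has a segment of length at least $w_l/2$ on which $V=w_l^{-2}$. Hence $c_l\langle O_{l,i}\rangle\le C\int_{\rm pipe}(|\nabla g|^2+Vg^2)$.

Summing over $i$, we find $S_0\le C\E$ and $S_l\le CN_l^{-2}S_{l-1}+C\E$ for $1\le l<k$. Since $N_0$ is large, $S_{k-1}\le C\E$. By \eqref{plug},
\begin{equation}\label{boxk}
w_k^{-2}\sum_{j:\ {\rm plug}\ (k,j)\ {\rm present}}\ \int_{X_{k,j}}g^2\le C\E .
\end{equation}

If $y<Y_k-N_kD_k$, the same argument gives $S_k\le C\E$. If $y>Y_k-N_kD_k$, the plug $(k,N_k)$ is present, and the blind pipes of generation $k$ cross $X_{k,N_k}$ in disjoint segments of volume $\approx w_k\rho_k^d$. Then \eqref{pipe} and \eqref{boxk} bound their contribution, and again $S_k\le C\E$.

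Now apply \eqref{pipe} with $X'$ a whole pipe, and \eqref{plug} with $l=k+1$. We obtain
\begin{equation}\label{boxk1}
D_k^{-2}\sum_i\int_{{\rm pipe}\,(k,i)}g^2+D_k^{-2}\sum_j\int_{{\rm plate}\,(k+1,j)}g^2+w_{k+1}^{-2}\sum_j\int_{X_{k+1,j}}g^2\le C\E .
\end{equation}

\smallskip\noindent{\bf Step 3.} In $\{s>D_{k+1}\}$, the gradient of $\Psi$ vanishes outside the pipes of generation $k$ and the pieces of generation $k+1$. We have $\nabla_\xi\Psi=0$ and $|\partial_y\Psi|\le1/D_k$ everywhere, and $\partial_s\Psi=0$ on plates and plugs. In view of \eqref{boxk1}, three sets remain.
\begin{itemize}
\item The parts of the pipes of generation $k$ where $\partial_s\Psi\ne0$. There $|\partial_s\Psi|\le2/w_k$ and $\tau_k>\sigma$. So the next plate in the direction of increasing $s$ has its plug present, and the pipe reaches it.
\item The parts of the pipes of generation $k+1$ with $D_{k+1}<s\le s_{k+1,N_{k+1}}$. There $|\nabla\Psi|\le C/w_{k+1}$, and the preceding plate is within distance $w_{k+1}$.
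\item The parts of those pipes with $s>s_{k+1,N_{k+1}}$. There $|\nabla\Psi|\le1/D_k$, and the preceding plate is within distance $D_{k+1}\le D_k$.
\end{itemize}
In each case, segments parallel to the $s$-axis join the set, within $\o_y$, to the box $X_{k,j}$ or $X_{k+1,j}$ of the plate indicated. Integration along these segments, with \eqref{boxk} and \eqref{boxk1}, completes the proof.\qed

\subsection{An almost harmonic step function}

Let $\H$ be the space of functions in $W^{1,2}(\o)$ that vanish for $y>Y_1$. The set $\o\cap\{y\le Y_1\}$ is bounded, so $\|\nabla\phi\|_2$ is an equivalent norm on $\H$ by Lemma \ref{iso}. Let $U$ be the minimizer in $\H$ of
$$\int_\o|\nabla U|^2+V(U-{\rm sign}\,s)^2 .$$
By uniqueness $U$ is odd in $s$, and by truncation $|U|\le1$. Let $F_k$ equal $V({\rm sign}\,s-U)$ on $G_k$ and on its mirror image, and $0$ elsewhere. Let $u_k\in\H$ satisfy $\int\nabla u_k\cdot\nabla\phi=\int F_k\phi$ for every $\phi\in\H$.

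\begin{proposition}\label{step}
The functions $u_k$ are odd in $s$ and nonnegative in $\o^+$. They satisfy $\|\nabla u_k\|_2^2\le N_k^Cw_k^{n-2}$ and $U=\sum_ku_k$. Moreover, if $k\ge5N_k$, then
\begin{equation}\label{expsmall}
\frac1{|G_k|}\int_{G_k}(1-U)^2+\|u_k\|_\infty\le e^{-cN_k/M_k}.
\end{equation}
\end{proposition}

\noindent{\bf Proof.} The datum $F_k$ is odd and nonnegative in $\o^+$. Hence $u_k$ is odd, and testing with its negative part on $\o^+$ shows that $u_k\ge0$ there. The energy bound follows from Lemma \ref{iso} and \eqref{hyp}. Thus $\sum u_k$ converges in $\H$. It satisfies the same equation as $U$ against bounded test functions, and so it equals $U$.

Fix $l\ge5N_l$, and fix $\vartheta\in(0,1]$, depending only on $n$, with $\vartheta^2C_0\le\frac12$. Let $\beta(y)$ be piecewise affine with $\beta(Y_k)=D_{k+1}$ for all $k$. Define on $\o^+\cap\{y<Y_1\}$
$$\eta=\chi\Big(\frac s{\beta(y)}\Big)\,\chi\Big(\frac{Y_1-y}{Y_1-Y_2}\Big)\exp\big(\vartheta\min\{\Psi,P_l+N_l\}\big),$$
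and set $\eta=0$ elsewhere. This function is bounded. For $Y_{k+1}<y<Y_k$, its gradient is at most $N_k^Cw_k^{-1}\sup\eta$, and is supported in a set of measure at most $N_k^Cw_k^n$. Hence $\eta\in\H$.

Let $g=\eta(1-U)$. Testing the equation for $U$ with $\eta g$ gives
$$\int|\nabla g|^2+Vg^2=\int|\nabla\eta|^2(1-U)^2 .$$
Let $W$ be the union of $\o^+\cap\{Y_2<y<Y_1\}$ and the sets $W_k$, $k\ge2$. In $\o^+\cap\{y<Y_1\}$ outside $W$, both cutoffs equal $1$, so the last integrand is at most $\vartheta^2|\nabla\Psi|^2g^2$. By Lemma \ref{hardy}, this part can be absorbed into the left-hand side. Using \eqref{psi}, and $\Psi\le P_1+2N_1$ for $y>Y_2$, we obtain
\begin{equation}\label{agmon}
\int Vg^2\le8\int_W|\nabla\eta|^2\le N_1^C\pi_1e^{4\vartheta N_1}+\sum_{k\ge2}N_k^Cw_k^{n-2}e^{2\vartheta\min\{P_{k+1},\,P_l+N_l\}},
\end{equation}
where $\pi_k=w_k^{n-2}e^{2\vartheta P_k}$. Since $M_k\ge\log^2N_k$ and $N_0$ is large, $\pi_{k+1}\ge2\pi_k$.

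Put $\Pi=\pi_le^{2\vartheta N_l}$ and $l'=l+\lfloor N_l/(8M_l)\rfloor$. Then $N_{l'}\le2N_l$ and $P_{l'+1}\le P_l+N_l/2$. The right-hand side of \eqref{agmon} splits as follows.
\begin{itemize}
\item The first term is at most $N_l^C2^{-l}e^{2N_l}\Pi\le N_l^Ce^{-N_l}\Pi$.
\item The terms with $k\le l'$ add up to at most $N_l^C\pi_{l'+1}\le N_l^Ce^{-\vartheta N_l}\Pi$.
\item The terms with $k>l'$ add up to at most $N_l^C2^{l-l'}\Pi$, because $w_k\le4^{l-k}w_l$ and $N_k\le N_l+k-l$.
\end{itemize}
By \eqref{psi}, the left-hand side of \eqref{agmon} is at least $N_l^{-C}\Pi$ times the mean of $(1-U)^2$ over $G_l$. Hence this mean is at most $\varepsilon=e^{-cN_l/M_l}$.

It follows that $1-U\le\varepsilon^{1/4}$ on $G_l$ outside a set of measure at most $\varepsilon^{1/2}|G_l|$. Split $F_l$ accordingly. Lemma \ref{sup}, \eqref{mod} and \eqref{hyp} give
$$\|u_l\|_\infty\le Cw_l^{-2}\omega(|G_l|^{1/n})^2\big(\varepsilon^{1/4}+\varepsilon^{1/(2n)}\big)\le N_l^C\varepsilon^{1/(2n)}.$$
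This proves \eqref{expsmall}, with a smaller $c$.\qed

\section{The H\"older exponent}\label{lip}

Theorems \ref{T1} and \ref{T3} both follow from the next inequality of Harnack type.

\begin{proposition}\label{harnack}
Let $\kappa>1/a_n$. There exist $K$ and $L_0$, depending on $n$ and $\kappa$, with the following property. Let $L\ge L_0$, let $\o$ be an $\omega$-epigraph with $\omega(r)=L\max\{r,\sqrt r\}$, and let $h\ge0$ be Neumann harmonic in $B_{L^K}$. Then
$$h\ge e^{-L^\kappa}h(0,10L)\qquad\hbox{in $\o\cap B_{1/2}$.}$$
\end{proposition}

\noindent{\bf Proof.} On adding a small constant, we may assume that $\inf h>0$. Fix $\delta\in(0,\frac12)$ with $1/a_n+\delta<\kappa$. Choose integers $J$, $K$ and $I$, in this order, such that
$$\delta J\ge6n+14,\qquad K=J+4,\qquad\delta(I-2)\ge nK+2n+7.$$
In this proof $C$ may depend on $n$ and $\kappa$, and $L$ is as large as needed. Set
$$\gamma=L^{\frac1{2(n-2)}},\qquad\theta=L^\delta,\qquad N=\theta\gamma^{n-3}=L^{1/a_n+\delta},\qquad\varepsilon=L^{-2n-7},\qquad T=3I(J+2),$$
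and, for $0\le j\le J+2$,
$$H_j=10L\gamma^{J+2-j},\qquad R_j=\theta H_j/N=\gamma^{3-n}H_j,\qquad t_j=3I(J+1-j).$$
Since $n\ge4$, we have $1\le R_j\le H_j/\gamma$.

\smallskip\noindent{\bf Step 1.} We choose a band of levels which the solution mostly avoids on the vertical axis. Consider the $2J+2$ disjoint closed intervals of radius $TN$ centered at
$$\lambda_l=\log h(0,10L)-3TNl,\qquad1\le l\le2J+2.$$
For each $l$, add up over $0\le j\le J$ the proportions of $y\in[H_j,2H_j]$ for which $\log h(0,y)$ lies in the $l$-th interval. These sums total at most $J+1$, so one of them is at most $\frac12$. Fix such an $l$, and put
$$v=\log h-\lambda_l,\qquad g=|v|/N.$$
Call a height $y$ \emph{good} if $g(0,y)>T$. Good heights fill at least half of each interval $[H_j,2H_j]$, $0\le j\le J$.

We shall select good heights $y_j\in[H_j,2H_j]$. Given $y_j$, let $g_j=g(\cdot,y_j)$. Let $\ell_j(x)$ be the infimum of the lengths of curves joining $x$ to $0$ in $\o_{y_j}$, with $\ell_j(x)=\infty$ if there is none. The sections $\o_{y_j}$ decrease with $j$, so $g_{j-1}$ is defined on $\o_{y_j}$, and $\ell_{j-1}\le\ell_j$. Set
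$$E_j=\int_{\{\ell_j<IR_j,\ \ g_j<t_j+2I,\ \ g_{j-1}>t_{j-1}+I\}}|\nabla g_j|^2\,dx,$$
where the last condition is omitted for $j=0$.

If $H\ge10L$, $x\in\o_{H/2}$ and $y\ge H$, then the ball of radius $H/(4L)$ centered at $(x,y)$ lies in $\o$. The interior gradient estimate for positive harmonic functions therefore gives
\begin{equation}\label{grad}
|\nabla v(x,y)|\le CL/H
\end{equation}
at such points of $B_{L^K/2}$. Now $LR_{j+2}/H_j=N/\theta$ and $T-1\ge t_j+2I$. Hence
\begin{equation}\label{chain}
g_j(x)>t_j+2I\quad\hbox{if $x$ is joined to $0$ in $\o_{H_j/2}$ by a curve of length less than $IR_{j+2}$.}
\end{equation}

\smallskip\noindent{\bf Step 2.} Let $1\le j\le J$, and suppose that $y_0,\dots,y_j$ have been chosen with $E_0,\dots,E_j$ finite. Put $\E=E_j+E_{j-1}+\varepsilon$, and define on $\o_{y_j}$
$$p=\big(\min\{g_j-t_j,\ \ g_{j-1}-t_{j-1}-I,\ \ I-\ell_j/R_j\}\big)_+ .$$
We claim that
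\begin{equation}\label{claim}
\int_{\{p(x)\ge I-1,\ \ |y|\le2H_{j+1},\ \ g<t_j-I\}}|\nabla v|^2\le CH_{j+1}\E .
\end{equation}

The function $p$ is locally Lipschitz, and $p<I$ a.e. Where $p>0$ and the minimum is attained by the first entry, a.e.\ point lies in the domain of integration of $E_j$. Where it is attained by the second, a.e.\ point lies in that of $E_{j-1}$; for $j\ge2$, the condition on $g_{j-2}$ holds by \eqref{chain}. Consequently,
\begin{equation}\label{gradp}
|\nabla p|^2\le R_j^{-2}+q,\qquad\hbox{where $q\ge0$ and }\int q\,dx\le\E .
\end{equation}

For $0\le i\le I-2$, let $A_i$ be the set of those $x$ such that $p(x)>i$ and $g(x,y)<t_j-i$ for some $y$ with $\max\{f(x),(i-I)H_j\}<y<y_j$. Let $m_i=|A_i|/R_j^2$, so that $m_0\le L^{nK}$.

For $i\le I-3$, apply \eqref{band} with $R=L^K$, $y^*=y_j$, $b=(t_j-i-\frac12)N$, $b'=(t_j-i)N$, and
$$\eta=\chi(p-i)\,\chi(I-i+y/H_j).$$
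This is allowed because $g_j>t_j$ wherever $p>0$. The last term in \eqref{band} is less than $\varepsilon$. Points with $\eta>0$ and $|v|<b'$ lie over $A_i$. Thus, by \eqref{gradp},
$$\int_{\{y<y_j,\ |v|<b\}}\eta^2|\nabla v|^2\le CH_j(m_i+\E).$$

Over each $x\in A_{i+1}$ there is a vertical segment in $\o\cap\{y<y_j\}$, of length at most $CH_j$, on which $\eta=1$ and $|v|<b$, and along which $|v|$ changes by at least $N/2$. So the left-hand side is at least $N^2|A_{i+1}|/(CH_j)$. Since $H_j/N=R_j/\theta$,
$$m_{i+1}\le C\theta^{-2}(m_i+\E)\le\theta^{-1}(m_i+\E).$$
By the choice of $I$, it follows that $m_{I-2}\le\theta^{2-I}L^{nK}+\E\le2\E$.

Apply \eqref{band} once more, now with $b=(t_j-I)N$, $b'=(t_j-I+2)N$, and
$$\eta=\chi(p-I+2)\,\chi(3-|y|/H_{j+1}).$$
Points with $\eta>0$ and $|v|<b'$ lie over $A_{I-2}$. Since $H_{j+1}\ge R_j$, the right-hand side of \eqref{band} is at most $CH_{j+1}(m_{I-2}+\E)$. This proves \eqref{claim}.

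\smallskip\noindent{\bf Step 3.} We select the heights. By \eqref{moser} in a ball of radius $CH_0$, there are good $y_0$ and $y_1$ with
$$E_0,E_1\le X:=C\gamma H_0^{n-3}.$$
Suppose that $y_0,\dots,y_j$ have been chosen, with $1\le j<J$. Whatever $y_{j+1}\in[H_{j+1},2H_{j+1}]$ is, on the domain of integration of $E_{j+1}$ we have
$$g_{j+1}<t_j-I,\qquad g_j>t_j+I,\qquad\ell_j<IR_{j+1}\le R_j,\qquad g_{j-1}>t_{j-1}+2I.$$
The last inequality comes from \eqref{chain}. In particular $p\ge I-1$ there. By \eqref{claim} and Fubini's theorem, there is a good $y_{j+1}$ such that
$$E_{j+1}\le\frac C{N^2}(E_j+E_{j-1}+\varepsilon)\le\frac\theta{3N^2}(E_j+E_{j-1}+\varepsilon).$$
By induction, $E_j\le X(\sqrt\theta/N)^{j-1}+\varepsilon$ for $0\le j\le J$. Since $N/\sqrt\theta=\gamma^{n-3}\sqrt\theta$,
$$X(\sqrt\theta/N)^{J-2}\le CL^{n-3}\gamma^{4(n-3)+1}\theta^{1-J/2}\le L^n\theta^{-J/2}\le\varepsilon .$$
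Thus $E_J+E_{J-1}\le4\varepsilon$.

\smallskip\noindent{\bf Step 4.} Use \eqref{claim} with $j=J$. By \eqref{chain} for $J$ and $J-1$, we have $p(x)\ge I-1$ for $|x|<1$. Hence
$$\int_{\{|x|<1,\ |y|\le10L,\ |v|<N\}}|\nabla v|^2\le CL^2\varepsilon .$$
For $|x|<1$, inequality \eqref{grad} gives $v(x,10L)\ge3TN-C>N$. Integrating along vertical segments, we find
$$|\{v<0\}\cap B_1|\le CL^3\varepsilon\le L^{-2n-1}.$$
Lemma \ref{small}, applied to $e^v$, now shows that in $\o\cap B_{1/2}$
$$h\ge\tfrac12e^{\lambda_l}\ge e^{-CN}h(0,10L).$$
Since $CN\le L^\kappa$, the proof is complete.\qed

Apply Proposition \ref{harnack} to $u-\inf u$ and to $\sup u-u$, and rescale using \eqref{mod}. We obtain, for any $\omega$-epigraph and any Neumann harmonic function $u$ in $B_{L^Kr}$,
\begin{equation}\label{decay}
\osc_{\o\cap B_{r/2}}u\le\big(1-e^{-L^\kappa}\big)\osc_{\o\cap B_{L^Kr}}u,\qquad\hbox{provided that }L=\omega(r)/r\ge L_0 .
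\end{equation}

\medskip\noindent{\bf Proof of Theorem \ref{T3}.} Iterate \eqref{decay}, with some $\kappa'\in(1/a_n,\kappa)$ in place of $\kappa$. This gives \eqref{holder} with the exponent $e^{-L^{\kappa'}}/\log(2L^K)$, which exceeds $e^{-L^\kappa}$ for large $L$.\qed

\noindent{\bf Proof of Theorem \ref{T4}.} Choose $\kappa'$ with $\max\{\kappa,\frac15\}<\kappa'<1/a_n$. In Section \ref{model} take $\omega(r)=Lr$, and $N_k=N=\lfloor L^{\kappa'}\rfloor$ for all $k$. Then \eqref{hyp} holds for large $L$. Write $M$ for the common value of the $M_k$.

By Proposition \ref{step}, the function $u=\sum_{k<5N}u_k$ is odd in $s$ and satisfies $|u|\le1$. It is Neumann harmonic in $B_R$ for $R=w_{5N}$. Let $m=\lfloor e^{cN/(2M)}\rfloor$, with $c$ as in \eqref{expsmall}. Then
$$\sum_{5N\le k\le2m}\|u_k\|_\infty\le\tfrac18.$$
For $k>2m$, Lemma \ref{iso} and the energy bound show that the mean of $u_k$ over $G_m$ is at most $N^C(w_k/w_m)^{(n-2)/2}$. These means add up to less than $\frac18$. The mean of $U$ over $G_m$ is at least $\frac34$, so that of $u$ is at least $\frac12$.

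Since $u$ is odd, its oscillation is at least $1$ on any ball $B_r$ containing $G_m$. One can take $r=N^Cw_m$, and then
$$r/R\le2^{-m/2}\le\exp(-\exp(L^\kappa)).$$
A dilation completes the proof.\qed

\section{Continuity of solutions and eigenfunctions}\label{cont}

\noindent{\bf Proof of Theorem \ref{T1}.} As recalled in Section \ref{prel}, eigenfunctions and solutions with bounded data are bounded. It therefore suffices to consider \eqref{weak} with $u$ and $F$ bounded. Such a function $u$ is continuous in $\o$, and we show that it has a limit at each boundary point. We may assume that the point is $0$, and that $\o$ agrees with an $\omega_a$-epigraph near it.

Choose $\kappa>1/a_n$ with $a\kappa<1$. Let
$$r_i=e^{-i^2},\qquad L_i=\frac{\omega_a(2r_{i+1})}{2r_{i+1}},\qquad o_i=\osc_{\o\cap B_{r_i}}u.$$
Then $L_i\to\infty$ and $L_i=O(\log^ai)$. So, for large $i$, we have $L_i\ge L_0$, $2L_i^Kr_{i+1}\le r_i$ and $e^{-L_i^\kappa}\ge1/i$.

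Let $v_i$ solve \eqref{weak} in the space of functions vanishing outside $B_{r_i}$. By Lemma \ref{sup}, $\|v_i\|_\infty=O(r_i)$. The function $u-v_i$ is Neumann harmonic in $B_{r_i}$, and \eqref{decay} gives
$$o_{i+1}\le(1-1/i)\,o_i+O(r_i).$$
Hence $(i-1)o_i$ is bounded, and $o_i\to0$.\qed

\noindent{\bf Proof of Theorem \ref{T2}.} Since $a_n\le4$, we may assume that $a\le5$. Fix $\beta$ with $1<\beta<a/a_n$, and a large integer $k_*$. In Section \ref{model} take
$$\omega=\omega_a,\qquad N_k=\lfloor\log^\beta(k+k_*)\rfloor,\qquad w_0=e^{-k_*}.$$
Then $k+k_*\le\log(1/w_k)\le(k+k_*)^2$. So $\omega(w_k)/w_k$ is comparable to $N_k^{a/\beta}$, and \eqref{hyp} holds.

Since $\beta>1$, the series $\sum e^{-cN_k/M_k}$ converges. By Proposition \ref{step}, there is $k_1$ such that $u=\sum_{k<k_1}u_k$ satisfies $\|U-u\|_\infty\le\frac14$. Thus the mean of $u$ over $G_k$ is at least $\frac12$ for all large $k$.

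We now pass to a bounded domain. Let $\mathcal O\subset\{y>Y_1\}$ be a smooth bounded convex domain, symmetric in $s$, whose boundary contains a neighborhood of $\overline{\o_{Y_1}}\times\{Y_1\}$ in the hyperplane $\{y=Y_1\}$. Set
$$\widetilde\o=\mathcal O\cup(\o\cap\{y\le Y_1\}).$$
Near each boundary point, $\widetilde\o$ is either smooth or the epigraph of $\min\{f,Y_1\}$. Hence it is a bounded domain of class $\omega_a$.

The function $F=\sum_{k<k_1}F_k$ is bounded, odd in $s$, and nonnegative for $s>0$. Let $\tilde u$ be the odd solution to \eqref{weak} in $\widetilde\o$. Testing with its negative part on $\{s>0\}$ shows that $\tilde u\ge0$ there. Consequently $(u-\tilde u)_+1_{\{s>0\}}$ vanishes for $y>Y_1$, and is a test function in the equations for both $u$ and $\tilde u$. It follows that $\tilde u\ge u$ for $s>0$.

The sets $G_k$ shrink to $0$. For large $k$, the mean of $\tilde u$ is at least $\frac12$ on $G_k$, and at most $-\frac12$ on its mirror image. So $\tilde u$ has no limit at $0$.

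Finally, the heat semigroup of $\widetilde\o$ is a contraction on $L^\infty$, and therefore
$$\|\tilde u-e^{t\Delta}\tilde u\|_\infty=\Big\|\int_0^te^{t'\Delta}F\,dt'\Big\|_\infty\le t\|F\|_\infty .$$
By \eqref{ultra}, the eigenfunction expansion of $e^{t\Delta}\tilde u$ converges uniformly. Thus $\tilde u$ is a uniform limit of finite linear combinations of eigenfunctions, and some eigenfunction has no limit at $0$.\qed

\section{An application}\label{appl}

The Neumann heat semigroup is the transition semigroup of reflecting Brownian motion, and its action on $C(\overline\o)$ plays a central role in \cite{BH,Bi,FT}. The same threshold governs this action.

\begin{corollary}
If $a<a_n$ and $\o$ is a bounded domain of class $\omega_a$, then $e^{t\Delta}$ maps $L^2(\o)$ into $C(\overline\o)$ for every $t>0$. If $a>a_n$, there is a bounded domain $\o$ of class $\omega_a$ such that $e^{t\Delta}$ does not map $C(\overline\o)$ into itself for any $t>0$.
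\end{corollary}

\noindent{\bf Proof.} By \eqref{ultra}, the eigenfunction expansion of $e^{t\Delta}\phi$ converges uniformly for every $\phi\in L^2(\o)$. The first assertion thus follows from Theorem \ref{T1}.

For the second, take the domain of Theorem \ref{T2}. Suppose that $e^{t\Delta}$ preserves $C(\overline\o)$ for some $t>0$. By density and \eqref{ultra}, it then maps $L^2(\o)$ into $C(\overline\o)$. So every eigenfunction belongs to $C(\overline\o)$, a contradiction.\qed

\end{document}
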